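\documentclass[oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{oldtheorem}{Theorem}
\renewcommand{\theoldtheorem}{\Roman{oldtheorem}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\disc}{\overline{\Delta}}

\begin{document}

\title{Runge approximation of singular holomorphic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
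We prove that a holomorphic foliation on a convex domain of $\C^n$, of any codimension and with arbitrary singularities, is a limit of foliations of $\C^n$. This answers the question of Dinh and Sibony on approximation by entire integrable forms. As a consequence of the proof, every germ of singular foliation is analytically equivalent to an entire one. The same results hold for Poisson structures.
\end{abstract}

\maketitle

\section{Introduction}

Runge's theorem, in the form given to it by Oka and Weil, says that a holomorphic function on a convex domain of $\C^n$ is a locally uniform limit of entire functions. The same is then true of vector fields, and so of foliations by curves. The argument breaks down for leaves of higher dimension. A foliation of codimension $q$ defined by $1$-forms $\omega_1,\dots,\omega_q$ is subject to the Frobenius condition
\begin{equation}\label{frob}
d\omega_j\wedge\omega_1\wedge\dots\wedge\omega_q=0,\qquad j=1,\dots,q,
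\end{equation}
which is lost when the coefficients are approximated one by one. Dinh and Sibony \cite[\S 11]{DS} ask whether forms on a polydisc that satisfy \eqref{frob}, and are independent at a generic point, can be approximated by entire forms that satisfy \eqref{frob}. For nonsingular foliations the question is raised by Forstneri\v{c} \cite[Problem 9.16.8]{F17}, who had proved the following in \cite{F03}:

\begin{oldtheorem}\label{old1}
Let $K\subset\C^n$ be compact and convex, and let $q<n$. Every holomorphic submersion from a neighborhood of $K$ to $\C^q$ is a uniform limit on $K$ of holomorphic submersions $\C^n\to\C^q$.
\end{oldtheorem}

The case $q=n$ was obtained only recently \cite{Eq}:

\begin{oldtheorem}\label{old2}
Every locally biholomorphic map from a neighborhood of a closed polydisc $P\subset\C^n$ to $\C^n$ is a uniform limit on $P$ of locally biholomorphic maps $\C^n\to\C^n$.
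\end{oldtheorem}

Both results deal with nonsingular foliations having a full set of first integrals. A general foliation has no first integrals, so there is no map to approximate. Singular points add a local difficulty. They have no general normal form, their analytic type may vary along the singular set, and it is not clear that a given germ occurs in any foliation of $\C^n$. We show that no assumption on the singularities is needed. Throughout the paper $n\ge 2$, and $\|\cdot\|_K$ is the supremum norm on $K$.

\begin{maintheorem}\label{thmA}
Let $\omega_1,\dots,\omega_q$ be holomorphic $1$-forms on a convex domain $\Omega\subset\C^n$ which are linearly independent at some point and satisfy \eqref{frob}. Given a compact set $K\subset\Omega$ and $\epsilon>0$, there are entire $1$-forms $\omega'_1,\dots,\omega'_q$ with the same two properties such that $\|\omega_j'-\omega_j\|_K<\epsilon$ for all $j$.
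\end{maintheorem}

In fact the foliation does not have to be perturbed. Up to a change of coordinates close to the identity, it extends to $\C^n$, and it acquires no new kind of singularity:

\begin{maintheorem}\label{thmB}
Let $\F$ be a singular holomorphic foliation on a convex domain $\Omega\subset\C^n$. Given a compact set $K\subset\Omega$ and $\epsilon>0$, there are a singular holomorphic foliation $\G$ on $\C^n$ and an injective holomorphic map $\phi$ from a neighborhood of $K$ to $\C^n$ such that:
\begin{enumerate}
\item $\|\phi-\id\|_K<\epsilon$, and $\F=\phi^*\G$ near $K$;
\item every germ of $\G$ is analytically equivalent to a germ of $\F$.
\end{enumerate}
\end{maintheorem}

In particular, $\G$ is nonsingular if $\F$ is. The main new point, however, is local, and concerns the singular case:

\begin{maintheorem}\label{thmC}
Every germ of singular holomorphic foliation at $(\C^n,0)$ is analytically equivalent to the germ at the origin of a foliation of $\C^n$. If the singularity is isolated, this foliation can be chosen with no other singular point.
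\end{maintheorem}

One cannot ask for a polynomial foliation in Theorem \ref{thmC}, even when $n=2$ (see \cite{GT}). Dinh and Sibony also ask about approximation by polynomial forms, a question related to a conjecture of Bogomolov (see \cite{DG}). Our construction is transcendental and says nothing about it.

The only property of foliations that we use is that they are standard at a generic point. So the proof applies to other structures, for instance:

\begin{maintheorem}\label{thmD}
Theorem \ref{thmB} holds for holomorphic Poisson structures, and for $k$-tuples of commuting holomorphic vector fields that are linearly independent at some point. In particular, every holomorphic Poisson structure on a convex domain is a locally uniform limit of entire Poisson structures, and every germ of holomorphic Poisson structure is isomorphic to the germ of an entire one.
\end{maintheorem}

Our tools are the Anders\'en--Lempert theorem \cite{AL} and Forstneri\v{c}'s splitting lemma \cite{F03}. The way they are combined is close to several arguments in Oka theory. Kusakabe \cite{Ku} obtains approximation on convex sets from sprays over convex sets, and Alarc\'on and Forstneri\v{c} \cite{AF} build holomorphic curves by gluing local lifts to $\C^n$. The closest works are \cite{Eq} and the paper of An, Du, Guo, Wang and Xie \cite{ADGWX}. The latter derives the Oka property of a manifold from a local condition, by an argument that, like ours, combines gluing with polynomial maps of high degree. Those results concern maps into a manifold. Here there is no target manifold, and the extension is exact. What allows us to reach the singularities is that a structure on a polydisc can be extended as soon as it is under control on \emph{one face}, whatever happens inside (Proposition \ref{engine}).

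The paper is organized as follows. Section \ref{sec:sheaves} defines entire models and states a general result, Theorem \ref{general}, which contains the theorems above. Section \ref{sec:tools} collects the tools. In section \ref{sec:ext} we extend a structure in the direction of one coordinate, and in section \ref{sec:poly} we iterate this construction. Theorem \ref{general} is proved in section \ref{sec:convex}. Finally, Theorems \ref{thmA}--\ref{thmD} are deduced in section \ref{sec:proofs}.

\section{Foliations, natural sheaves and entire models}\label{sec:sheaves}

By an \emph{embedding} we mean an injective holomorphic map from an open subset of $\C^n$ to $\C^n$. The words ``near $K$'' mean ``on some open neighborhood of $K$''. We write $\disc(c,r)$ for the closed disc of center $c$ and radius $r$ in $\C$.

An \emph{integrable Pfaff system} of rank $q$ on an open set $U\subset\C^n$ is a coherent subsheaf $\N\subset\Omega^1_U$, of rank $q$ at generic points, such that $d\theta\wedge\theta_1\wedge\dots\wedge\theta_q=0$ for all local sections $\theta,\theta_1,\dots,\theta_q$ of $\N$. It is a \emph{singular foliation} if $\Omega^1_U/\N$ has no torsion. Its \emph{singular set}, where $\Omega^1_U/\N$ is not locally free, is a nowhere dense analytic subset. Outside this set, Frobenius' theorem gives local coordinates in which $\N$ is generated by $dz_1,\dots,dz_q$.

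\begin{defn}
A \emph{natural sheaf} is a sheaf of sets $\cS$ on $\C^n$, together with a map $\phi^*:\cS(V)\to\cS(U)$ for each embedding $\phi:U\to V$, such that $(\psi\circ\phi)^*=\phi^*\circ\psi^*$ and inclusions act by restriction. Two germs of sections are \emph{isomorphic} if one is the pull-back of the other by a germ of biholomorphism. Sections over $\C^n$ are called \emph{entire}.
\end{defn}

Integrable Pfaff systems of rank $q$ form a natural sheaf. So do Poisson structures, and $k$-tuples of commuting vector fields. If $\sigma$ is a section of a natural sheaf $\cS$, the sections all of whose germs are isomorphic to germs of $\sigma$ form a natural subsheaf, which we denote by $\cS_\sigma$.

\begin{defn}
An embedding $\phi:U\to\C^n$ is a \emph{Runge embedding} if it is a locally uniform limit, on $U$, of holomorphic automorphisms of $\C^n$.
\end{defn}

\begin{defn}
Let $\sigma$ be a section of a natural sheaf $\cS$ near a compact set $K$. We say that $\sigma$ has an \emph{entire model along $K$} if there are $\tau\in\cS(\C^n)$ and a Runge embedding $\phi$ of a neighborhood of $K$ such that $\sigma=\phi^*\tau$ on this neighborhood. If $K=\{p\}$, we speak of an entire model \emph{at} $p$.
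\end{defn}

An entire model along $K$ is also a model along every compact subset of some neighborhood of $K$. In particular, the points at which $\sigma$ has an entire model form an open set. The result to be proved in sections \ref{sec:ext}--\ref{sec:convex} is the following:

\begin{thm}\label{general}
Let $\sigma$ be a section of a natural sheaf over an open set $U\subset\C^n$. Suppose that $\sigma$ has an entire model at every point outside a nowhere dense analytic subset of $U$. Then $\sigma$ has an entire model $(\tau,\phi)$ along every compact convex set $K\subset U$, and $\|\phi-\id\|_K$ can be made arbitrarily small.
\end{thm}

From now until the end of section \ref{sec:convex}, a natural sheaf $\cS$ is fixed, and ``section'' means section of $\cS$.

\section{Runge embeddings and gluing}\label{sec:tools}

We use the two results below. The second is stated only in the case that we need.

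\begin{thm}[{\cite[Th. 2.1]{AL}}]\label{ALthm}
An embedding of a convex domain of $\C^n$, $n\ge2$, onto a Runge domain is a Runge embedding.
\end{thm}

\begin{thm}[{\cite[Th. 4.1]{F03}, \cite[Th. 9.7.1]{F17}}]\label{split}
Let $A,B\subset\C^n$ be compact sets such that $A\cup B$ is convex and $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. Let $\tilde C$ be an open neighborhood of $A\cap B$. Then $A$ and $B$ have open neighborhoods $A'$ and $B'$ with the following property. Given $\eta>0$, for every embedding $\gamma$ of $\tilde C$ that is uniformly close enough to the identity there are embeddings $\alpha$ of $A'$ and $\beta$ of $B'$, both $\eta$-close to the identity, such that
\[
\gamma\circ\alpha=\beta\quad\text{on }A'\cap B'.
\]
\end{thm}

The conclusion persists if $A'$ and $B'$ are replaced by smaller neighborhoods.

\begin{lem}\label{runge}
The following properties hold.
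\begin{enumerate}
\item Restrictions, compositions and inverses of Runge embeddings are Runge embeddings. If automorphisms $\Psi_\nu$ converge to an embedding $\phi$ locally uniformly on $U$, then $\Psi_\nu^{-1}\circ\phi\to\id$ locally uniformly on $U$.
\item Every embedding is a Runge embedding on a small ball around any point of its domain.
\item Let $N$ be an open neighborhood of a compact convex set $L$. If a holomorphic map $\theta:N\to\C^n$ is uniformly close enough to the identity, then it is a Runge embedding near $L$. Moreover, it has an inverse $\theta^{-1}$ near $L$, with values in $N$, which is a Runge embedding.
\item Let $\Omega_0\subset\C$ be a bounded simply connected domain containing $0$, and let $a$ be a univalent function on $\Omega_0$ with $a(0)=0$. Then
\[
F(z)=\frac{a(z_1)}{z_1}\,z
\]
is a Runge embedding of $\Omega_0\times\C^{n-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
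If $\Psi_\nu\to\phi$ on $U$, the inverse function theorem shows that $\Psi_\nu^{-1}\to\phi^{-1}$ locally uniformly on $\phi(U)$. This gives (1).

Convex domains are Runge, and an embedding sends small balls onto convex domains. So (2) follows from Theorem \ref{ALthm}.

For (3), take a smoothly bounded, strongly convex domain $N_0$ with $L\subset N_0\Subset N$. By Cauchy's estimates, $\theta$ is $C^2$-close to the identity near $\overline{N}_0$. Hence it embeds $N_0$ onto a convex domain containing $L$, and we apply Theorem \ref{ALthm} and (1).

In (4), the function $a(\zeta)/\zeta$ is holomorphic and has no zeros. So $F$ is an embedding onto $a(\Omega_0)\times\C^{n-1}$. Let $\kappa$ be a conformal map from the unit disc onto $\Omega_0$, and put $\Lambda=\kappa\times\id$. Simply connected plane domains are Runge, so Theorem \ref{ALthm} applies to both $\Lambda$ and $F\circ\Lambda$. We conclude by (1).
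\end{proof}

By (2), a section has an entire model at $p$ if and only if its germ at $p$ is isomorphic to a germ of an entire section. By (1), entire models can be transported. Namely, suppose that $\sigma=\psi^*\sigma'$ near $K$, where $\psi$ is a Runge embedding, and that $\sigma'$ has an entire model along a compact set containing $\psi(K)$. Then $\sigma$ has an entire model along $K$. We will use these two facts without further mention.

\section{Extension in one direction}\label{sec:ext}

We start with a lemma in one variable. Let $D\subset\C$ be a compact convex set with $0\in\Int D$, and let $c_1,\dots,c_m$ be distinct points of $\partial D$. Take $r<R_1$ with $D\subset\{|\zeta|<r\}$, and $\delta>0$ so small that the sets
\[
W_j=\{\zeta:\ r\le|\zeta|\le R_1,\ |\arg(\zeta/c_j)|\le\delta\}
\]
are pairwise disjoint. Put $e_j=rc_j/|c_j|$, let $T_j$ be the segment $[c_j,e_j]$, and set
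\begin{equation}\label{wheel}
E=D\cup\bigcup_{j=1}^m(T_j\cup W_j).
\end{equation}
Let $\rho:E\to D$ be the identity on $D$ and the constant $c_j$ on $T_j\cup W_j$.

\begin{lem}\label{pinch}
The map $\rho$ is a uniform limit on $E$ of polynomials that vanish at $0$, each of which is univalent on a bounded simply connected neighborhood of $E$.
\end{lem}

\begin{proof}
For small $\eta>0$ define $h:E\to\C$ as follows. On $D$ it is the identity. On $W_j$ it is given by $h(\zeta)=(1+\eta)c_j+\eta^2(\zeta-e_j)$. On $T_j$ it is a diffeomorphism onto the segment $[c_j,(1+\eta)c_j]$ that agrees with these two formulas near the endpoints. The distance from $(1+\eta)c_j$ to $D$ is of order $\eta$, so $h$ is injective when $\eta$ is small. Moreover $h\to\rho$ uniformly as $\eta\to0$. It is therefore enough to approximate $h$, for a fixed $\eta$.

Let $h'$ be the derivative of $h$ along $E$. It is continuous, it has no zeros, and it is holomorphic in $\Int E$. Each segment $T_j$ meets $D$ and $W_j$ non-tangentially. Hence there is a constant $C$ such that any two points $\zeta,\zeta'\in E$ are joined in $E$ by a piecewise smooth path of length at most $C|\zeta-\zeta'|$. The set $h(E)$ has the same property, so that $|h(\zeta)-h(\zeta')|\ge\kappa|\zeta-\zeta'|$ on $E$ for some $\kappa>0$.

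Since $\C\setminus E$ is connected, Mergelyan's theorem gives polynomials $a$ with $a(0)=0$ and $\|a'-h'\|_E$ as small as we like. Integrating along the paths above, we get
\[
|(a-h)(\zeta)-(a-h)(\zeta')|\le C\,\|a'-h'\|_E\,|\zeta-\zeta'|.
\]
Thus $a$ is close to $h$ on $E$, it is injective on $E$, and $a'$ has no zeros on $E$. It follows that $a$ is univalent near $E$. Finally, a continuum with connected complement has a basis of simply connected neighborhoods.
\end{proof}

Given $Q\subset\C^n$ and $X\subset\C$, we write
\[
Q[X]=\{z\in Q:\ z_1\in X\},\qquad Q[c]=Q[\{c\}].
\]

\begin{prop}\label{extension}
Let $Q\subset\C^n$ be a closed convex set, with $0\in\Int Q$, on which the projection $z\mapsto z_1$ is proper. Let $D$ be a compact convex subset of the projection of $Q$, with $0\in\Int D$, and put $K=Q[D]$. Let $\sigma$ be a section near $K$ that has an entire model along $Q[c]$ for every $c\in\partial D$.

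Given $M>0$ and $\epsilon>0$, for every large enough $R$ there are a section $\sigma'$ near $Q[\disc(0,R+M)]$ and an embedding $G$ near $K$ such that:
\begin{enumerate}
\item $\|G-\id\|_K<\epsilon$, and $\sigma'=G^*\sigma$ near $K$;
\item $\sigma'$ has an entire model at every point of $Q[\disc(0,R+M)]\setminus K$;
\item $\sigma'$ has an entire model along $Q[\disc(c,M)]$ whenever $|c|=R$.
\end{enumerate}
\end{prop}

Nothing is assumed about $\sigma$ over the interior of $D$.

\begin{proof}
Let $U$ be the domain of $\sigma$. We divide the proof into four steps.

\medskip\noindent\emph{Step 1: subdivision of the plane.}
By compactness, there are points $c_1,\dots,c_m$, $m\ge3$, dividing $\partial D$ into consecutive closed arcs $I_j$ from $c_j$ to $c_{j+1}$, such that $\sigma$ has an entire model along each $Q[I_j]$. Indices are taken modulo $m$. We write
\[
\sigma=\phi_j^*\tau_j\quad\text{on }V_j,\qquad Q[I_j]\subset V_j\subset U,
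\]
where $V_j$ is open, $\tau_j$ is entire and $\phi_j$ is a Runge embedding of $V_j$.

As $\delta$ decreases to $0$, the compact sets
\[
Z_j=\{e^{-it}w:\ |t|\le\delta,\ w\in Q[e^{it}c_j]\}
\]
decrease to $Q[c_j]$. Fix $\delta\in(0,\pi/2)$ such that $Z_j\subset V_{j-1}\cap V_j$ for all $j$, and such that the angles between the $c_j$ exceed $2\delta$. Put $r=2\max_{\zeta\in D}|\zeta|$. Let $R$ be any number with
\begin{equation}\label{Rlarge}
R-M-1\ge r,\qquad R\sin\delta\ge M+1,
\end{equation}
and put $R_1=R+M+1$. These data define the set $E$ of \eqref{wheel}. Set
\[
S_j=W_j\cup W_{j+1}\cup\{t\zeta:\ \zeta\in I_j,\ t\ge1,\ |t\zeta|\le R_1\}.
\]
The sets $S_j$ cover $\disc(0,R_1)\setminus\Int D$, two distinct ones meet only inside $E$, and
\[
E_j:=S_j\cap E=I_j\cup T_j\cup W_j\cup T_{j+1}\cup W_{j+1}.
\]
If $|c|=R$, then by \eqref{Rlarge} the points of $\disc(c,M+1)$ have modulus between $r$ and $R_1$, and argument within $\delta$ of $\arg c$. Hence
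\begin{equation}\label{fardisc}
\text{each disc $\disc(c,M+1)$ with $|c|=R$ is contained in some $S_j$.}
\end{equation}

\medskip\noindent\emph{Step 2: extension over $E$.}
Consider the map $F_0(z)=(\rho(z_1)/z_1)\,z$ on the compact set $Q[E]$. It is the identity on $K$. If $z\in Q[T_j\cup W_j]$, write $z_1=se^{it}c_j$ with $s\ge1$ and $|t|\le\delta$. Then $z/s\in Q$, because $Q$ is convex and contains $0$. Therefore $F_0(z)=e^{-it}z/s$ belongs to $Z_j$. This shows that
\[
F_0(Q[E])\subset U,\qquad F_0(Q[E_j])\subset V_j .
\]
Take a polynomial $a$ as in Lemma \ref{pinch}, and let $F$ be the Runge embedding associated to it by Lemma \ref{runge}(4). As $a$ tends to $\rho$, the quotient $a(\zeta)/\zeta$ tends to $\rho(\zeta)/\zeta$ uniformly on $E$; near $0$ this follows from the maximum principle. So we can fix $a$ in such a way that $\|F-\id\|_K<\epsilon/2$ and that the open sets $O=F^{-1}(U)$ and $O_j=F^{-1}(V_j)$ satisfy
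\[
Q[E]\subset O,\qquad Q[E_j]\subset O_j .
\]
Put $\sigma_1=F^*\sigma$. On $O_j$ we have $\sigma_1=\psi_j^*\tau_j$, where $\psi_j=\phi_j\circ F$ is a Runge embedding.

\medskip\noindent\emph{Step 3: gluing.}
Put $X_j=Q[S_j]$, and let $d(z)$ be the distance from $z_1$ to $E$. For $s>0$ define
\[
A=\{z\in Q[\disc(0,R_1)]:\ d(z)\le2s\},\qquad B_j=\{z\in X_j:\ d(z)\ge s\}.
\]
Fix $s$ so small that $A\subset O$ and $A\cap X_j\subset O_j$ for all $j$. The compact sets $B_j$ are pairwise disjoint. If $B$ is their union, then $A\cup B=Q[\disc(0,R_1)]$ is convex, and the closures of $A\setminus B$ and $B\setminus A$ are disjoint.

Choose open sets $\tilde C_j$, with pairwise disjoint closures, such that $A\cap B_j\subset\tilde C_j\Subset O_j$. Let $A'$ and $B'$ be given by Theorem \ref{split} for $\tilde C=\bigcup\tilde C_j$. After shrinking them, we may assume that $A'\Subset O$, and that $B'$ is a disjoint union of neighborhoods $B_j'$ of the sets $B_j$ with $A'\cap B_j'\Subset\tilde C_j$. Choose also open sets $A_j'$ with
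\[
A\cap X_j\subset A_j'\Subset A'\cap O_j .
\]
All these sets are now fixed.

Let $\Psi_j$ be an automorphism of $\C^n$ approximating $\psi_j$. Put $\gamma_j=\Psi_j^{-1}\circ\psi_j$ and $\tau_j'=\Psi_j^*\tau_j$. Then $\tau_j'$ is entire, and
\[
\sigma_1=\gamma_j^*\tau_j'\quad\text{on }O_j .
\]
By Lemma \ref{runge}(1), we can make $\gamma_j$ as close to the identity as we like on any compact subset of $O_j$. Apply Theorem \ref{split} to the embedding $\gamma$ that equals $\gamma_j$ on $\tilde C_j$. We obtain $\alpha$ and $\beta$, as close to the identity as we like, with $\gamma_j\circ\alpha=\beta$ on $A'\cap B_j'$. On this set
\[
\alpha^*\sigma_1=(\gamma_j\circ\alpha)^*\tau_j'=\beta^*\tau_j'.
\]
Consequently, the formulas
\begin{equation}\label{glued}
\sigma'=(F\circ\alpha)^*\sigma\ \text{ on }A',\qquad \sigma'=\beta^*\tau_j'\ \text{ on }B_j'
\end{equation}
define a section $\sigma'$ near $Q[\disc(0,R_1)]$.

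\medskip\noindent\emph{Step 4: the three properties.}
Property (1) holds with $G=F\circ\alpha$, provided that $\alpha$ is close enough to the identity.

The open set $X_j'=A_j'\cup B_j'$ is a fixed neighborhood of $X_j$. Define $\theta_j:X_j'\to\C^n$ by $\theta_j=\gamma_j\circ\alpha$ on $A_j'$ and $\theta_j=\beta$ on $B_j'$. This map is well defined, locally biholomorphic, and as close to the identity as we like. By \eqref{glued}, we have $\sigma'=\theta_j^*\tau_j'$ on every open subset of $X_j'$ on which $\theta_j$ is injective. Since the sets $X_j$ cover $Q[\disc(0,R_1)]\setminus K$, we obtain (2).

Finally, choose finitely many points $c'$ on the circle $|c'|=R$ so that every disc $\disc(c,M)$ with $|c|=R$ lies in one of the discs $\disc(c',M+1)$. By \eqref{fardisc}, each compact convex set $Q[\disc(c',M+1)]$ is contained in some $X_j$. By Lemma \ref{runge}(3), if the approximations in Step 3 are good enough, then $\theta_j$ is a Runge embedding near this set. This proves (3).
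\end{proof}

\section{Bordered polydiscs}\label{sec:poly}

In what follows polydiscs are closed, and some of their radii may be zero. We call a polydisc \emph{solid} if all its radii are positive.

\begin{defn}
Let $\sigma$ be a section near $P=\prod_{l=1}^n\disc(0,r_l)$, and suppose that $r_i>0$. We say that $(\sigma,P)$ is \emph{bordered in the direction $i$} if $\sigma$ has an entire model along $P\cap\{z_i=c\}$ for every $c$ with $|c|=r_i$.
\end{defn}

This condition is preserved when all the radii are increased by a small number $\eta>0$. Indeed, a model along one slice is also a model along the nearby slices of the enlarged polydisc, and the circle $|c|=r_i$ is compact.

The next lemma says that the polydisc can be enlarged in the bordered direction, and that afterwards it is bordered in any other direction of our choice.

\begin{lem}\label{turn}
Let $P$ be a solid polydisc, and let $(\sigma,P)$ be bordered in the direction $i$. Let $j\ne i$, $M\ge r_i$ and $\epsilon>0$, and let $L\subset\Int P$ be compact. Denote by $P^+$ the polydisc obtained from $P$ by replacing $r_i$ with $M$. Then there are a section $\sigma^+$ near $P^+$ and an embedding $G$ near $L$ such that:
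\begin{enumerate}
\item $\|G-\id\|_L<\epsilon$, and $\sigma^+=G^*\sigma$ near $L$;
\item $(\sigma^+,P^+)$ is bordered in the direction $j$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $i=1$ and $j=2$. Apply Proposition \ref{extension} with
\[
Q=\C\times\prod_{l\ge2}\disc(0,r_l),\qquad D=\disc(0,r_1),
\]
the given $M$, and $\epsilon/2$ in place of $\epsilon$. We obtain a number $R$, a section $\sigma'$ and an embedding $G_1$. For a positive integer $N$, consider the automorphism
\[
H(z)=\bigl(z_1+R\,(z_2/r_2)^N,\ z_2,\dots,z_n\bigr).
\]
It maps $P^+$ into $Q[\disc(0,R+M)]$, so $\sigma^+=H^*\sigma'$ is defined near $P^+$. If $|b|=r_2$, then $H$ maps the slice $P^+\cap\{z_2=b\}$ into $Q[\disc(c,M)]$, where $c=R(b/r_2)^N$ has modulus $R$. Hence (2) follows from Proposition \ref{extension}(3).

As $N\to\infty$, the map $H$ tends to the identity uniformly near $L$. For large $N$ we thus have $H(L)\subset\Int P$, and (1) holds with $G=G_1\circ H$.
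\end{proof}

\begin{prop}\label{engine}
If $(\sigma,P)$ is bordered in some direction, then $\sigma$ has an entire model along $P$.
\end{prop}

\begin{proof}
Enlarge $P$ slightly to a solid polydisc $P_0$ such that $(\sigma,P_0)$ is bordered in a direction $i_0$. Put $\sigma_0=\sigma$. Let $i_0,i_1,i_2,\dots$ run cyclically through $1,\dots,n$, and let $P_{\nu+1}$ be obtained from $P_\nu$ by adding $1$ to the radius of index $i_\nu$. The polydiscs $P_\nu$ exhaust $\C^n$. Choose polydiscs $L_\nu$, $\nu\ge-1$, which also exhaust $\C^n$ and satisfy
\[
P\subset\Int L_{-1},\qquad L_{\nu-1}\subset\Int L_\nu,\qquad L_\nu\subset\Int P_\nu\qquad(\nu\ge0).
\]
Let $d_\nu$ be the distance from $L_{\nu-1}$ to $\C^n\setminus L_\nu$, and let $N_\nu$ be the open $d_\nu/2$-neighborhood of $L_{\nu-1}$. Choose numbers $\epsilon_\nu>0$ whose tails $s_\nu=\sum_{l\ge\nu}\epsilon_l$ are so small that:
\begin{enumerate}
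\item[(a)] $s_\nu<d_\nu/2$;
\item[(b)] every holomorphic map $N_\nu\to\C^n$ within $s_\nu$ of the identity is injective on $L_{\nu-1}$;
\item[(c)] Lemma \ref{runge}(3), with $L=P$ and $N=\Int L_{-1}$, applies to every map within $s_0$ of the identity.
\end{enumerate}
Lemma \ref{turn} gives, inductively, sections $\sigma_\nu$ near $P_\nu$ and embeddings $G_\nu$ near $L_\nu$ such that $(\sigma_\nu,P_\nu)$ is bordered in the direction $i_\nu$ and
\[
\sigma_{\nu+1}=G_\nu^*\sigma_\nu\ \text{ near }L_\nu,\qquad \|G_\nu-\id\|_{L_\nu}<\epsilon_\nu .
\]

Let $\mu\ge\nu$. By (a), the successive images of a point of $N_\nu$ under $G_\mu,G_{\mu-1},\dots,G_\nu$ stay in $L_\nu$. Hence $G_\nu\circ\dots\circ G_\mu$ is defined on $N_\nu$, and it is within $s_\nu$ of the identity. By Montel's theorem and a diagonal argument, there is a sequence of indices $\mu\to\infty$ along which these maps converge for every $\nu$. The limits $\Theta_\nu:N_\nu\to\C^n$ are within $s_\nu$ of the identity, and $\Theta_\nu=G_\nu\circ\Theta_{\nu+1}$ on $N_\nu$. By (b), $\Theta_\nu$ is an embedding of $\Int L_{\nu-1}$. On this set we have
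\[
\Theta_{\nu+1}^*\sigma_{\nu+1}=\Theta_{\nu+1}^*G_\nu^*\sigma_\nu=\Theta_\nu^*\sigma_\nu .
\]
So there is an entire section $\tau$ such that $\tau=\Theta_\nu^*\sigma_\nu$ on $\Int L_{\nu-1}$ for all $\nu$. By (c), the map $\phi=\Theta_0^{-1}$ is a Runge embedding near $P$, and $\sigma=\phi^*\tau$ there.
\end{proof}

The construction does not multiply singular points. To state this, let $\cR\subset\cS$ be a natural subsheaf. We call a point \emph{singular} for $\sigma$ if the germ of $\sigma$ at this point does not belong to $\cR$.

\begin{lem}\label{count}
In Proposition \ref{engine}, suppose that $\sigma$ has at most one singular point, and that the entire models along the boundary slices can be taken in $\cR(\C^n)$. Then $\sigma$ has an entire model along $P$ with at most one singular point.
\end{lem}

\begin{proof}
In the proof of Proposition \ref{extension}, take all the $\tau_j$ in $\cR(\C^n)$. By \eqref{glued}, the section $\sigma'$ has no singular point in $B'$, and on $A'$ it is the pull-back of $\sigma$ by an embedding. So it has at most one singular point. The models that give Proposition \ref{extension}(3) are the $\tau_j'$, which belong to $\cR(\C^n)$. Since the map $H$ of Lemma \ref{turn} is an automorphism, both hypotheses pass from $\sigma$ to $\sigma^+$, and hence to all the $\sigma_\nu$. On each set $\Int L_{\nu-1}$, the section $\tau$ is the pull-back of $\sigma_\nu$ by an embedding, and the result follows.
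\end{proof}

\section{Entire models along convex sets}\label{sec:convex}

We first consider sections that have an entire model at every point.

\begin{prop}\label{polydisc}
If $\sigma$ has an entire model at every point of a polydisc $P$, then it has an entire model along $P$.
\end{prop}

\begin{proof}
We may center $P$ at the origin. We argue by induction on the number $k$ of nonzero radii. For $k=0$ there is nothing to prove. If $k>0$, take $i$ with $r_i>0$. The slices $P\cap\{z_i=c\}$ are polydiscs with $k-1$ nonzero radii. By the induction hypothesis $(\sigma,P)$ is bordered in the direction $i$, and Proposition \ref{engine} applies.
\end{proof}

\begin{prop}\label{convex}
If $\sigma$ has an entire model at every point of a compact convex set $L$, then it has an entire model along $L$.
\end{prop}

\begin{proof}
We show by induction on $k$ that the statement holds for the sets that have the form $L=L'\times P''$ in some affine coordinates, where $L'\subset\C^k$ is compact and convex and $P''\subset\C^{n-k}$ is a polydisc. The case $k=0$ is Proposition \ref{polydisc}, and the case $k=n$ is the one we want.

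Let $k\ge1$. The points at which $\sigma$ has an entire model form an open set, to which we restrict $\sigma$. This open set contains a set of the form
\[
K=(P'\cap H_1\cap\dots\cap H_m)\times P'''
\]
with $L\subset\Int K$. Here $P'\subset\C^k$ and $P'''\subset\C^{n-k}$ are solid polydiscs, and the $H_l\subset\C^k$ are closed real half-spaces. It is therefore enough to prove the following assertion: \emph{a section that has an entire model at every point of such a set $K$ has an entire model along every compact convex set $L\subset\Int K$.}

We use a second induction, on $m$. For $m=0$ we apply Proposition \ref{polydisc}. For $m\ge1$, put
\[
Q=(P'\cap H_1\cap\dots\cap H_{m-1})\times P'''.
\]
After an affine change of coordinates in $\C^k$ and a translation in $\C^{n-k}$, we have $0\in\Int K$ and $H_m=\{\operatorname{Re}z_1\le1\}$. If $D$ is the projection of $K$ to the $z_1$-axis, then $K=Q[D]$. For $c\in\partial D$, the slice $Q[c]$ is the product of a compact convex subset of $\C^{k-1}$ with the polydisc $\{c\}\times P'''$. By the induction on $k$, the section $\sigma$ has an entire model along it.

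Proposition \ref{extension}, with $R$ large, now gives a section $\sigma'$ near the compact set $Q$. Moreover, $\sigma'=G^*\sigma$ near $K$, where $G$ is as close to the identity on $K$ as we like. By items (1) and (2) of that proposition, $\sigma'$ has an entire model at every point of $Q$. Take a compact convex set $L_1$ with $L\subset\Int L_1$ and $L_1\subset\Int K$. By the induction on $m$, the section $\sigma'$ has an entire model along $L_1$. By Lemma \ref{runge}(3), we may assume that $G^{-1}$ is a Runge embedding near $L$ with values in $L_1$. Since $\sigma=(G^{-1})^*\sigma'$ near $L$, the assertion follows.
\end{proof}

We now remove the exceptional set.

\begin{prop}\label{removable}
Let $\sigma$ be a section over $U$ that has an entire model at every point outside a nowhere dense analytic subset $\Sigma\subset U$. Then $\sigma$ has an entire model at every point of $U$.
\end{prop}

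\begin{proof}
Let $p\in\Sigma$. Choose affine coordinates centered at $p$ such that $p$ is an isolated point of the intersection of $\Sigma$ with the $z_1$-axis. Take $r_1>0$ small, and then $r_2,\dots,r_n>0$ much smaller. The polydisc $P$ with these radii lies in $U$, and its face $P\cap\{|z_1|=r_1\}$ does not meet $\Sigma$. By Proposition \ref{polydisc}, the section $\sigma$ has an entire model along each slice $P\cap\{z_1=c\}$ with $|c|=r_1$. Thus $(\sigma,P)$ is bordered in the direction $1$. By Proposition \ref{engine}, $\sigma$ has an entire model along $P$, and in particular at $p$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{general}.}
Propositions \ref{removable} and \ref{convex} give an entire model $(\tau,\phi)$ along $K$. If $\Psi$ is an automorphism of $\C^n$, then $(\Psi^*\tau,\Psi^{-1}\circ\phi)$ is another one. By Lemma \ref{runge}(1), we can choose $\Psi$ so that $\Psi^{-1}\circ\phi$ is as close to the identity on $K$ as we like.
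\qed

\section{The proofs of Theorems \ref{thmA}--\ref{thmD}}\label{sec:proofs}

In all the statements we may replace $K$ by its convex hull.

\medskip\noindent\emph{Proof of Theorem \ref{thmB}.}
We prove the statement for any integrable Pfaff system $\N$ of rank $q$ on $\Omega$. Let $\cS$ be the sheaf of such systems, and consider the natural subsheaf $\cS_\N$. The system generated by $dz_1,\dots,dz_q$ is an entire section of $\cS_\N$. By Frobenius' theorem, it is a model for $\N$ at every nonsingular point. Theorem \ref{general}, applied to $\cS_\N$, gives an entire system $\N'$ and an embedding $\phi$ with $\|\phi-\id\|_K<\epsilon$ and $\N=\phi^*\N'$ near $K$. By the definition of $\cS_\N$, every germ of $\N'$ is isomorphic to a germ of $\N$. In particular, $\N'$ is a singular foliation if $\N$ is.
\qed

\medskip\noindent\emph{Proof of Theorem \ref{thmA}.}
The forms $\omega_j$ generate an integrable Pfaff system $\N$ which is a free sheaf of rank $q$. Take a compact convex set $K_1\subset\Omega$ with $K\subset\Int K_1$, and apply the preceding proof to $\N$ and $K_1$. If $\phi$ is close enough to the identity on $K_1$, the forms $\tilde\omega_j=(\phi^{-1})^*\omega_j$ are defined near $K$. They are a basis of $\N'$ there, and $\|\tilde\omega_j-\omega_j\|_K<\epsilon/2$ by Cauchy's estimates.

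The sheaf $\N'$ is locally free, since its germs are isomorphic to germs of $\N$. Holomorphic vector bundles on $\C^n$ are trivial \cite{Gr58}, so $\N'$ has a basis $\theta=(\theta_1,\dots,\theta_q)$ of entire $1$-forms. Near $K$ we can write $\tilde\omega=g\theta$, where $g$ is a holomorphic map to $GL_q(\C)$. By Grauert's approximation theorem \cite{Gr57}, the map $g$ is a uniform limit on the convex set $K$ of holomorphic maps $g':\C^n\to GL_q(\C)$. For $g'$ close enough to $g$, the forms $\omega'=g'\theta$ are within $\epsilon$ of the forms $\omega$ on $K$. They are a basis of $\N'$, so they are generically independent and satisfy \eqref{frob}.
\qed

\medskip
In \cite{DS} integrability is also written as $d\omega_j=\sum_l\omega_l\wedge\eta_{jl}$, with holomorphic $1$-forms $\eta_{jl}$. At singular points this is stronger than \eqref{frob}, but it is preserved as well. Indeed, it amounts to the local condition $d\N\subset\N\wedge\Omega^1$, which $\N'$ inherits from $\N$. Cartan's Theorem B then provides entire forms $\eta'_{jl}$ for the basis $\omega'$.

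\medskip\noindent\emph{Proof of Theorem \ref{thmC}.}
The first assertion follows from Theorem \ref{thmB}, applied to a representative on a ball and to $K=\{0\}$, after a translation.

Suppose that the singularity is isolated. Take a representative $\F$ whose only singular point is the origin, and a small solid polydisc $P$ centered there. Let $\cR$ be the sheaf of nonsingular foliations of the same codimension. The slices $P\cap\{z_1=c\}$ with $|c|=r_1$ contain no singular point. By Proposition \ref{polydisc}, applied to $\cR$, the foliation $\F$ has a nonsingular entire model along each of them. Lemma \ref{count} then gives an entire model along $P$ with exactly one singular point, which we move to the origin.
\qed

\medskip\noindent\emph{Proof of Theorem \ref{thmD}.}
A holomorphic Poisson structure $\sigma$ on $\Omega$ has its maximal rank $2\ell$ outside a nowhere dense analytic subset. Near a point of maximal rank, Darboux's theorem \cite[Ch. 1]{LPV} gives coordinates in which
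\[
\sigma=\sum_{j=1}^{\ell}\frac{\partial}{\partial z_j}\wedge\frac{\partial}{\partial z_{\ell+j}} .
\]
Likewise, near a point where $k$ commuting vector fields are independent, there are coordinates in which they are $\partial/\partial z_1,\dots,\partial/\partial z_k$. In both cases the normal form is an entire section of $\cS_\sigma$, where $\sigma$ denotes the given structure. So Theorem \ref{general} applies to $\cS_\sigma$, and gives the analogue of Theorem \ref{thmB}.

For the approximation, apply this to a compact convex set $K_1\subset\Omega$ with $K\subset\Int K_1$. The entire structure equals $(\phi^{-1})^*\sigma$ near $K$, and it tends to $\sigma$ uniformly on $K$ as $\|\phi-\id\|_{K_1}\to0$. The assertion about germs is the case where $K$ is a point.
\qed

\end{document}
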